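\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{rmk}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\ini}{{\rm in}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\cK}{\mathcal K}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\iv}{\langle v\rangle}
\newcommand{\Lp}{\varphi^{\rm L}}
\newcommand{\NLp}{\varphi^{\rm NL}}

\begin{document}

\title[Landau damping on the real line]{Regularity threshold of nonlinear Landau damping on the real line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study how much regularity is needed for nonlinear Landau damping in the one-dimensional Vlasov--Poisson system on the whole line. We prove that the linear decay rate fails for arbitrarily small perturbations in every Gevrey class of order greater than $2$, whereas order $3$ suffices on the torus. This holds for the screened interaction near every even, analytic, Penrose stable equilibrium, and for the Coulomb interaction near the Poisson equilibrium. In particular, the order $2$ in the stability theorem of D.~Wei is optimal. In the screened case we also show that, for a generic perturbation of the Maxwellian with nonnegative distribution function, the field is at least $t^{-1-o(1)}$ along a sequence of times. The linear rate is $t^{-2}$.
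\end{abstract}

\maketitle

\section{Introduction}

We consider the Vlasov--Poisson system on the real line,
\begin{equation*}({\rm VP})\qquad
\p_tF+v\p_xF+E\p_vF=0,\qquad (t,x,v)\in\R^+\times\R\times\R,
\end{equation*}
near a homogeneous equilibrium $\mu(v)$. The perturbation $f=F-\mu$ solves
\begin{equation}\label{eq:f}
\left\{\begin{array}{l}
\p_tf+v\p_xf+E\mu'(v)+E\p_vf=0,\\[2pt]
\hat E(t,k)=-ik\hat W(k)\hat\rho(t,k),\qquad \rho=\int_\R f\,dv,\\[2pt]
f|_{t=0}=f_\ini .
\end{array}\right.
\end{equation}
Two settings will be treated together.

\smallskip\noindent
{\bf (S) Screened interaction.} Here $\hat W(k)=q/(1+k^2)$ with $q=\pm1$. The equilibrium $\mu\in L^1$ is real and even, and for some $\theta_0>0$,
\begin{equation}\label{mu1}
|\p_\xi^j\hat\mu(\xi)|\le Ce^{-\theta_0\xi}\qquad(\xi>0,\ j=0,1,2).
\end{equation}
It satisfies the Penrose condition
\begin{equation}\label{mu2}
\inf_{k\in\R,\ \Re z\ge0}|1+\hat W(k)\cL(z)|>0,\qquad \cL(z)=\int_0^\infty e^{-z\xi}\,\xi\hat\mu(\xi)\,d\xi .
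\end{equation}
Examples are $\mu=0$ and, for $q=1$, the Maxwellian.

\smallskip\noindent
{\bf (C) Coulomb interaction.} Here $\hat W(k)=k^{-2}$, $q=1$, the field vanishes at infinity, and $\mu(v)=\frac1{\pi(1+v^2)}$ is the Poisson equilibrium. Since $\hat\mu=e^{-|\xi|}$, the bound \eqref{mu1} still holds.

\subsection{Backgrounds}
Under free transport, $\hat\rho(t,k)=\hat f_\ini(k,kt)$. Smooth integrable data therefore give
\begin{equation}\label{rate}
\|\p_x\rho(t)\|_{L^\infty}\le C(1+t)^{-2}.
\end{equation}
The linearization of \eqref{eq:f} has the same rate. In case (S) one has $\|E\|_{L^\infty}\le\|\p_x\rho\|_{L^\infty}$, so the field also decays like $t^{-2}$. The obstacle to a nonlinear version of \eqref{rate} is the plasma echo.

On the torus, the following is known.
\begin{itemize}
\item Nonlinear damping was proved by Mouhot and Villani \cite{MV}. It holds in Gevrey classes of order less than $3$ \cite{BMM16,GNR21}, and at order $3$ \cite{IPWW2}.
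\item Bedrossian \cite{Be1} showed that echoes prevent a Sobolev analogue. Zillinger \cite{Z} identified order $3$ as the threshold for a linearized echo problem. Luo \cite{Luo} constructed a solution with infinitely many cascades.
\end{itemize}
On $\R^d$, dispersion weakens the echoes.
\begin{itemize}
\item For the screened interaction, finite regularity suffices when $d\ge3$ \cite{BMM18,HKNR} and when $d=2$ \cite{HNX}. See \cite{HL} for large periodic boxes.
\item For the Coulomb interaction near the Poisson equilibrium, damping was proved for $d=3$ in \cite{IPWW1}, and for neutral data when $d=2$ in \cite{IN}.
\item For $d=1$, the method of \cite{HNX} does not apply, as its authors note. Near $\mu=0$, Iacobelli, Rossi and Widmayer \cite{IRW} obtained long-time stability for analytic data. Wei \cite{Wei} then proved global stability in case (S) with $\mu=0$: if $f_\ini\in W^{4,1}$ is smooth and
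\begin{equation}\label{wei}
\|(\p_x+\p_v)^{n+1}f_\ini\|_{L^1}\le 10^{-4}(n!)^2\quad\text{for all }n\ge0,
\end{equation}
then $|\p_x^n\rho|\le10^{-3}3^n(n!)^2(1+t)^{-n-1}$ for all $n\ge0$.
\end{itemize}
Low dimensions are among the open directions in \cite[Section 6]{Be2}; see also the discussion in \cite{IRW}. Condition \eqref{wei} asks for Gevrey order $2$, which is more regularity than is needed either on the torus or in higher dimensions. We answer the following question.

\smallskip
{\it Is Gevrey order $2$ really needed for \eqref{rate} on the line? Or is finite regularity, or the order $3$ of the torus, enough?}

\subsection{Main results}
For $\gamma\ge2$, $\lambda>0$, $a\ge0$ and $m\ge2$, let $X$ be the Banach space of real functions with
\begin{equation}\label{X}
\|f\|_X=\sum_{i,n\ge0}\frac{\lambda^{i+n}}{((i+n)!)^{\gamma}}\,
\big\|\langle x\rangle^a\iv^m\p_x^i\p_v^nf\big\|_{L^1(\R^2)}<\infty .
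\end{equation}
Thus $\gamma$ is the Gevrey order, and the case $a=0$ corresponds to \eqref{wei}.

\begin{thm}\label{thm1}
Assume {\rm(S)} or {\rm(C)}, and let $\gamma>2+a$. There is $c>0$ with the following property. For every $0<\eps\le1$ and every sufficiently large $T$, there exist a Schwartz function $f_\ini$ with
\[
\|f_\ini\|_X\le\eps,\qquad \int_\R f_\ini(x,v)\,dx=0,
\]
a time $t_*\in(T,2T)$, and a classical solution of \eqref{eq:f} on $[0,t_*]$ such that
\begin{equation}\label{lower}
\min\big\{\|E(t_*)\|_{L^\infty},\ \|\p_x\rho(t_*)\|_{L^\infty}\big\}\ge c\,(\eps T)^{\frac2{2+a}}\,T^{-2}.
\end{equation}
For $a=0$ the right side is $c\eps/T$. Moreover:
\begin{itemize}
\item[(1)] the conclusion also holds for $\gamma=2+a$, provided $\lambda\le c_0\eps$, where $c_0=c_0(\mu,a,m)>0$;
\item[(2)] if $\iv^N\mu$ has a positive lower bound for some $N$, as in case {\rm(C)}, then $\mu+f_\ini>0$.
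\end{itemize}
\end{thm}

In case (S) all solutions with data in $X$ are global (Lemma \ref{lem:cauchy}), and the failure of damping is generic.

\begin{thm}\label{thm2}
Assume {\rm(S)}, and let $a=0$, $\gamma>2$. Consider the property
\begin{equation}\label{generic}
\limsup_{t\to\infty}\ t^{1+\vartheta}\|E(t)\|_{L^\infty}=\infty\qquad\text{for every }\vartheta>0 .
\end{equation}
\begin{itemize}
\item[(1)] The data satisfying \eqref{generic} contain a dense $G_\delta$ subset of $X$.
\item[(2)] Suppose that $0\le\mu\le Ce^{-|v|^{1/2}}$ and $\mu(0)>0$, as for the Maxwellian. Then they also contain a dense $G_\delta$ subset of $X_+=\{f_\ini\in X:\ \mu+f_\ini\ge0\}$.
\end{itemize}
In particular, there are such data of arbitrarily small norm.
\end{thm}

\begin{rmk}
Take $\mu=0$, $a=0$ and $\lambda$ large. Theorem \ref{thm1} shows that Wei's theorem becomes false if $10^{-4}(n!)^2$ in \eqref{wei} is replaced by $\eps(n!)^\gamma$, for any $\gamma>2$ and $\eps>0$. So the critical order in that setting is exactly $2$. By (1), smallness relative to the radius is needed even at order $2$.
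\end{rmk}

\begin{rmk}
Any Sobolev or H\"older norm with polynomial weights is dominated by \eqref{X} when $a,m$ are large. Hence \eqref{rate} cannot hold uniformly on a small ball of any such space, in contrast with the finite regularity theory for $d\ge2$. The profile $g(t,x,v)=f(t,x+vt,v)$ also grows. Indeed, $\|\p_x\rho\|_{L^\infty}\le t^{-2}\|\p_v^2g\|_{L^1}$, so \eqref{lower} with $a=0$ gives $\|\p_v^2g(t_*)\|_{L^1}\ge c\eps T$.
\end{rmk}

\begin{rmk}
We indicate what is not proved here. For $\mu\ne0$ we show the necessity of order $2$, and do not address its sufficiency. For $a>0$ we do not claim that $2+a$ is optimal. For $\mu=0$ our data change sign. This is allowed in \eqref{wei}, but leaves open the threshold for nonnegative data near vacuum.
\end{rmk}

\subsection{Challenges and ideas}
Our starting point is the work of Li, Liu and Zhao \cite{LLZ} on Couette flow in the whole plane. They observed that with a continuous horizontal frequency the critical times form a continuum, and echoes become stronger than in the periodic case. They located the worst interactions by testing a toy model on a thin band of small frequencies. They controlled the echoes by integrating over the frequency, and they split the solution into an explicit linear part and a quadratically small remainder. These ideas give upper bounds in \cite{LLZ}. Our proof of a lower bound has analogous features.

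Here is the heuristic count. Take a background wave of amplitude $A$ whose spatial frequencies fill a band of size $\kappa$ at distance $\kappa$ from the origin. Its $L^1$ norm is $\eps\approx A/\kappa$. A density wave of frequency $k\gtrsim1$ at time $T$ produces an echo after a delay $\kappa T/k$, amplified by the factor $A\kappa T/k^2$. The chain is sustained when this factor is a large constant, and it has about $n=k/\kappa$ links. In terms of the velocity frequency $\eta=kT$, the total growth is $e^{cn}$ with
\[
n\approx(\eps\eta/\kappa)^{1/3}.
\]
On the torus $\kappa\ge1$, which gives order $3$. On the line $\kappa$ can be decreased until $k=n\kappa\approx1$. This gives $n\approx(\eps\eta)^{1/2}$.

Three difficulties must be overcome to make this a proof.

First, any error made before time $T$ could be amplified by $e^{C\sqrt{\eps T}}$. We choose data whose density vanishes identically up to time $T$, so there is no such error. Waves of this type underlie the periodic constructions in \cite{Be1,GNR22,Z}.

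Second, the echoes overlap and cannot be followed one at a time. Also, the response of $\mu$ changes each echo by a small fixed fraction, with no definite sign. We give the background a one-sided exponential tail in $\eta$. The full linearized kernel is then positive, and the growth can be computed by Fubini's theorem.

Third, the nonlinear terms must be controlled until the field reaches size $\eps/T$. We arrange that the linear part grows at more than half the largest possible rate. This is the classical mechanism of \cite{GS,Gr}. The loss of derivatives is absorbed by a shrinking radius of analyticity.

\subsection{Outline of the paper and Notations}
Section \ref{sec2} constructs the data and proves upper and lower bounds for the linearized problem. Section \ref{sec3} estimates the nonlinear part and proves Theorem \ref{thm1}. Section \ref{sec4} proves Theorem \ref{thm2}.

\smallskip\noindent{\bf Notations:} We write $\langle x\rangle=(1+x^2)^{1/2}$ and $\hat f(k,\xi)=\iint e^{-ikx-i\xi v}f\,dx\,dv$. The inverse Fourier transform of $\chi$ is $\check\chi$, and $*$ between functions of time is the causal convolution. The constant $C_\mu$ depends only on the constants in \eqref{mu1}--\eqref{mu2}. The constants $c$, $C$ and those implied by $\lesssim$ may also depend on the number $k_0$ fixed below. They never depend on the parameters $\kappa,T,H,\nu$.

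\section{Linear estimates}\label{sec2}

\subsection{The Volterra equation}
Set $\vp=i\hat E=k\hat W(k)\hat\rho$, and
\[
(\vp\star\hat f)(k,\xi)=\frac1{2\pi}\int_\R\vp(l)\hat f(k-l,\xi)\,dl .
\]
The first equation of \eqref{eq:f} becomes
\begin{equation}\label{eq:hatf}
\p_t\hat f-k\p_\xi\hat f+\xi\,\big(\vp\,\hat\mu(\xi)+\vp\star\hat f\big)=0 .
\end{equation}
Integrating along characteristics and taking $\xi=0$ gives
\begin{equation}\label{volterra}
\hat\rho(t,k)+\int_0^tk^2\hat W(k)(t-s)\hat\mu(k(t-s))\hat\rho(s,k)\,ds=S(t,k),
\end{equation}
where
\[
S(t,k)=\hat f_\ini(k,kt)-\int_0^tk(t-s)(\vp\star\hat f)(s,k,k(t-s))\,ds .
\]

\begin{lem}\label{lem:res}
For $k\ne0$, the solution of \eqref{volterra} is $\hat\rho=(1+R_k*)S$. The kernel $R_k$ is real, even in $k$, and for some $0<\theta\le\theta_0/4$,
\begin{equation}\label{res}
|R_k(t)|\le C_\mu|\hat W(k)|\,|k|\,e^{-2\theta|k|t},\qquad \|R_k\|_{L^1(\R^+)}\le C_\mu|\hat W(k)| .
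\end{equation}
In case {\rm(C)}, $R_k(t)=-e^{-|k|t}\sin t$.
\end{lem}

\begin{proof}
In case (C) the kernel in \eqref{volterra} is $te^{-|k|t}$. The formula for $R_k$ follows by Laplace transform, and $|R_k|\le te^{-|k|t}$ gives \eqref{res}.

In case (S) we use the variable $\xi=|k|t$. The kernel is then the real function $\hat W(k)\xi\hat\mu(\xi)$, with Laplace transform $\hat W\cL$. On $\Re z\ge-\theta_0/2$, the function $\cL'$ is bounded, and two integrations by parts give $|\cL(z)|\le C_\mu\langle z\rangle^{-2}$. Hence \eqref{mu2} persists on $\Re z\ge-2\theta$ for small $\theta$. Inverting $-\hat W\cL/(1+\hat W\cL)$ on the line $\Re z=-2\theta$ gives \eqref{res}.
\end{proof}

\subsection{The initial data}
Let $\delta=1/100$. Let $k_0\ge200$ be a large constant depending only on $C_\mu$, fixed in Lemma \ref{lem:upper} and Proposition \ref{prop:growth}. The free parameters are $\kappa,T,H$, subject to
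\begin{equation}\label{par}
0<\kappa\le1,\qquad H\ge1,\qquad \kappa T\ge C_0H,
\end{equation}
with $C_0$ a large constant. We set
\begin{equation}\label{par2}
\tau=\frac{\kappa T}{k_0},\qquad A=\frac{8k_0^2}{\kappa T},\qquad r=\frac{\delta}{\kappa T},\qquad J=\Big\lfloor\frac{\delta k_0}{\kappa}\Big\rfloor,
\end{equation}
and $I=[T,T+J\tau]\subset[T,(1+\delta)T]$.

Fix a Gevrey-$2$ function $\chi\ge0$ supported in $[1,1+\delta]$, with $\int\chi=1$. Let $\psi$ be the convolution of $H^{-1}\chi(\eta/H)$ with $\theta e^{-\theta\eta}\mathbf 1_{\eta>0}$. Then $\psi\ge0$ is smooth, is supported in $\eta\ge1$, and has integral $1$. Since $\psi'+\theta\psi\ge0$,
\begin{equation}\label{mono}
\eta\mapsto e^{\theta\eta}\psi(\eta)\quad\text{is nondecreasing.}
\end{equation}
For $C_0$ large we have $r\le\theta/2$, $rH\le1$, and
\begin{equation}\label{psi}
\int_0^{\delta\kappa T/2}\psi\,d\eta\ge1-\delta,\qquad
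\sum_{j\le2}\int\Big(1+\frac\eta H\Big)e^{r\eta}|\psi^{(j)}|\,d\eta\lesssim1 .
\end{equation}
Define the probability density $b$, its reflection $\tilde b$, and the inverse Fourier transform $B$ of $b$:
\[
b(k,\eta)=\frac1\kappa\chi\Big(-\frac k\kappa\Big)\psi(\eta),\qquad \tilde b(k,\eta)=b(-k,-\eta),
\]
\[
B(x,v)=\check\chi(-\kappa x)\,\check\chi(Hv)\,\frac{\theta}{\theta-iv}.
\]
With an amplitude $\alpha>0$ to be chosen, the initial datum is
\begin{equation}\label{data}
f_\ini=g^b+\alpha w,\qquad g^b=-4\pi qA\,\Re B,\qquad w=2q\,\Re\big(e^{ik_0(x+Tv)}B\big).
\end{equation}

The transform $\hat g^b=-2\pi qA(b+\tilde b)$ is supported in $k\eta<0$. So $f^b(t,x,v)=g^b(x-vt,v)$ has zero density for all $t\ge0$. For $k>0$ we have $\hat w(k,\eta)=q\,b(k-k_0,\eta-k_0T)$, which is supported in $k<k_0$, $\eta>k_0T$. So $\hat w(k,kt)=0$ for $t\le T$. Consequently
\begin{equation}\label{free}
f=f_\ini(x-vt,v),\quad E=0\qquad\text{solves \eqref{eq:f} exactly on }[0,T].
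\end{equation}
From now on all time integrals start at $T$, and all fields $\vp(t,k)$ are real and odd in $k$.

\subsection{Upper bounds}
For a function $n(t,k,\xi)$, put
\[
\cG[n](t,k)=k\hat W(k)\,(1+R_k*)\int_T^tk(t-s)\,n(s,k,k(t-s))\,ds .
\]
The linearization around $\mu+f^b$ is governed by $\cK\vp=-\cG[\vp\star\hat f^b]$. Explicitly,
\begin{equation}\label{K}
\begin{aligned}
\cK\vp&=k|\hat W(k)|\,(1+R_k*)S_\vp,\\
S_\vp(t,k)&=A\int_T^t\!\!\int_\R k(t-s)\,(b+\tilde b)(k-l,kt-ls)\,\vp(s,l)\,dl\,ds .
\end{aligned}
\end{equation}
For fixed $(s,l)$ with $s\in I$, we will use the variables $k'=k-l$, $\eta'=kt-ls$. They satisfy
\begin{equation}\label{cov}
dk'\,d\eta'=|k|\,dt\,dk,\qquad k(t-s)=\eta'-k's .
\end{equation}
On the support of $b$, the last quantity is at least $\kappa T$. Hence $t>s$ forces $l>k>0$ there. Likewise $l<k<0$ on the support of $\tilde b$.

Given $T_*\in I$, $\beta>0$ and $0\le\sigma\le r$, define
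\begin{align*}
\|\vp\|_\beta&=\int_T^{T_*}\!\!\int_\R e^{(T_*-t)(\beta/\tau+r|k|)}|\vp(t,k)|\,dk\,dt,\\
|n|_{t,\sigma}&=\sum_{j\le2}\iint e^{\sigma|\xi|+r(T_*-t)|k|}|\p_\xi^jn(k,\xi)|\,dk\,d\xi .
\end{align*}
The weight in $\|\cdot\|_\beta$ decreases in time. So at frequency $k$, the operator $1+R_k*$ costs at most a factor $1+C_\mu|\hat W(k)|$.

\begin{lem}\label{lem:upper}
If $k_0$ is large enough, then for every $T_*\in I$,
\begin{align}
\|\cK\vp\|_3&\le\tfrac12\|\vp\|_3,\label{Kup}\\
\|\cG[n]\|_3&\lesssim\tau\int_T^{T_*}e^{3(T_*-s)/\tau}\,|n(s)|_{s,0}\,ds.\label{Gup}
\end{align}
\end{lem}

\begin{proof}
Fix $(s,l)$, and write $y=(t-s)/\tau$ and $\xi=k(t-s)$. Only one of $b,\tilde b$ contributes to \eqref{K}, according to the sign of $l$. On its support, $|\xi|\ge\kappa T$, so $y\ge k_0/|k|$.

The weight at $(t,k)$, divided by the weight at $(s,l)$, is at most
\[
e^{-3y}e^{r(T_*-s)|k'|}\le e^{-3y}e^{2\delta^2}.
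\]
By \eqref{cov}, the norm of $\cK$ is therefore bounded by the supremum of
\[
e^{2\delta^2}A\,\frac{|\xi|}{k^2}\Big(1+\frac{C_\mu}{k^2}\Big)e^{-3y},
\]
because $b$ is a probability density and $|\hat W|\le k^{-2}$. Now
\[
A\frac{|\xi|}{k^2}=\frac{A\tau^2y^2}{|\xi|}\le8y^2,\qquad \frac1{k^2}\le\frac{y^2}{k_0^2},\qquad
\max_{y>0}8y^2e^{-3y}=\frac{32}{9e^2}<0.482 .
\]
Thus $\|\cK\|\le e^{2\delta^2}(0.482+C_\mu k_0^{-2})\le\frac12$ for large $k_0$. This is \eqref{Kup}.

For \eqref{Gup}, fix $s$ and $k$, and write $n=n(s,k,\cdot)$. In case (S), and in case (C) with $|k|\ge1$, both $|\hat W|$ and $|k\hat W|$ are at most $1$. It then suffices to note that
\[
\int_0^\infty e^{-3t/\tau}k^2|\hat W|\,t\,|n(kt)|\,dt\le\tau|k\hat W|\,\|n\|_{L^1}.
\]
In case (C) with $|k|\le1$, we use the identity $1+R_k*=-R_k*(\p_t+|k|)^2$, which is clear from the Laplace transform. We have
\[
(\p_t+|k|)^2\big[\mathbf 1_{t>0}\,t\,n(kt)\big]
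=n(0)\,\delta_{t=0}+\mathbf 1_{t>0}\big[2kn'+2|k|n+t\,(k^2n''+2k|k|n'+k^2n)\big].
\]
The total variation of this measure with weight $e^{-3t/\tau}$ is $\lesssim(1+|k|\tau)\|n\|_{W^{2,1}}$. On the other hand, $\int_0^\infty e^{-3t/\tau}|R_k|\,dt\le\tau/(3+|k|\tau)$. The product of these two bounds is $\lesssim\tau\|n\|_{W^{2,1}}$. Integrating in $k$ and $s$ gives \eqref{Gup}.
\end{proof}

\subsection{Growth of the echo chain}
Let
\[
\vp_0=k\hat W(k)(1+R_k*)\hat w(k,kt),\qquad \Lp=\sum_{n\ge0}\cK^n\vp_0 .
\]
By \eqref{Kup} the series converges on $I$, and $\Lp=\vp_0+\cK\Lp$.

\begin{prop}\label{prop:growth}
Let $k_0$ be large enough. For $k>0$, the function $\Lp$ is nonnegative and supported in $k_0/2\le k\le k_0$. There is an integer $1\le j_*\le J$ such that, with
\[
T_*=T+j_*\tau,\qquad M_*=\int_{T_*-\tau}^{T_*}\int_0^\infty\Lp\,dk\,dt,
\]
we have
\begin{equation}\label{growth}
M_*\ge c\,e^{1.6j_*+0.3J},\qquad \|\Lp\|_{3/2}\le CM_* .
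\end{equation}
\end{prop}

\begin{proof}
{\it Step 1: positivity.} Let $k\ge k_0/2$. Suppose that $S(t)\ge0$ and that $e^{\theta kt}S(t)$ is nondecreasing. By \eqref{res},
\begin{equation}\label{small}
|R_k*S|(t)\le C_\mu k^{-2}S(t)\int_0^\infty ke^{-\theta ks}\,ds\le\delta S(t),
\end{equation}
provided $k_0$ is large. Put
\[
\Omega=\{(t,k):\ t\in I,\ 0<k\le k_0,\ kt\ge k_0T\}.
\]
On $\Omega$ we have $k\ge k_0/(1+\delta)$.

We claim that for $k>0$, each $\vp_n=\cK^n\vp_0$ is nonnegative and supported in $\Omega$. The function $b(k-k_0,kt-k_0T)$ is supported in $\Omega$, and by \eqref{mono} it satisfies the hypothesis of \eqref{small}. This proves the claim for $n=0$. If the claim holds for $\vp_n$, then $S_{\vp_n}\ge0$ for $k>0$. It is supported in $\Omega$, since $k<l$ and $kt>ls$ in \eqref{K}. By \eqref{mono}, the function
\[
t\mapsto e^{\theta kt}\,\mathbf 1_{t>s}\,(t-s)\,b(k-l,kt-ls)
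\]
is nondecreasing. So \eqref{small} applies to $S_{\vp_n}$, and the claim follows for $n+1$.

Since $|\hat W|\ge(1-\delta)k_0^{-2}$ on $\Omega$, we have also obtained, for $k>0$,
\begin{equation}\label{pos}
\begin{aligned}
\vp_0(t,k)&\ge(1-2\delta)k_0^{-2}\,k\,b(k-k_0,kt-k_0T),\\
\vp_{n+1}(t,k)&\ge(1-2\delta)k_0^{-2}A\int_T^t\!\!\int_0^\infty k^2(t-s)\,b(k-l,kt-ls)\,\vp_n(s,l)\,dl\,ds .
\end{aligned}
\end{equation}

{\it Step 2: gain in one link.} Let $(s,l)\in\Omega$, and let $(k',\eta')\in\operatorname{supp}b$ with $\eta'\le\delta\kappa T/2$. By \eqref{cov}, the corresponding time $t$ satisfies
\begin{equation}\label{step}
0<t-s\le\frac{(\delta/2+(1+\delta)^2)\,\kappa T}{k_0/(1+\delta)-2\kappa}\le1.05\,\tau .
\end{equ.ation}
Let $N_n$ be the integral of $\vp_n$ over $k>0$ and $T\le t\le T+1.05(n+1)\tau$. It is defined as long as $1.05(n+1)\le J$.

We integrate \eqref{pos} using \eqref{cov}, \eqref{step}, \eqref{psi} and $k(t-s)\ge\kappa T$. This gives $N_0\ge\frac12k_0^{-2}$ and
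\[
N_{n+1}\ge(1-2\delta)(1-\delta)\frac{A\kappa T}{k_0^2}\,N_n\ge e^2N_n .
\]
Let $M_j$ be the integral of $\Lp$ over $k>0$ and $T+(j-1)\tau\le t\le T+j\tau$. Taking $n+1=\lfloor J/1.05\rfloor$, we get
\begin{equation}\label{total}
\sum_{j=1}^JM_j\ge N_n\ge c\,e^{1.9J}.
\end{equation}

{\it Step 3: choice of the final time.} Let $j_*$ maximize $e^{-1.6j}M_j$ over $1\le j\le J$. Then $M_j\le M_*e^{1.6(j-j_*)}$ for all $j$. Summing in $j$ and using \eqref{total} gives the first bound in \eqref{growth}. Since $rk_0\tau=\delta$, we also have
\[
\|\Lp\|_{3/2}\le2\sum_{j\le j_*}e^{(3/2+\delta)(j_*-j+1)}M_j\le CM_* . \qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{thm1}}\label{sec3}

\subsection{Decomposition}
We fix $T_*$ as in Proposition \ref{prop:growth}, and take
\begin{equation}\label{alpha}
\alpha=\frac{\nu}{\tau M_*},
\end{equation}
where $0<\nu<1$ is a small constant. Write $f=f^b+u$ on $[T,T_*]$. By \eqref{eq:hatf} and \eqref{free},
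\begin{equation}\label{eq:u}
\left\{\begin{array}{l}
\p_t\hat u-k\p_\xi\hat u+\xi\,\vp\star\hat u=-\xi\,\big(\vp\hat\mu+\vp\star\hat f^b\big),\\[2pt]
\hat u(T,k,\xi)=\alpha\hat w(k,\xi+kT).
\end{array}\right.
\end{equation}
For a given $\vp$, denote the solution of this linear problem by $\hat u[\vp]$. It is real and even in $(k,\xi)$.

The density of $f^b+u$ is $\hat u[\vp](t,k,0)$. By \eqref{volterra} and Lemma \ref{lem:res}, this density produces the field $\vp$ if
\[
\vp=\alpha\vp_0+\cK\vp-\cG\big[\vp\star\hat u[\vp]\big].
\]
We therefore split $\vp=\alpha\Lp+\NLp$, and solve
\begin{equation}\label{fixed}
\NLp=-(1-\cK)^{-1}\cG\big[\vp\star\hat u[\vp]\big]\qquad\text{in the ball }\ \|\NLp\|_3\le\nu/\tau .
\end{equation}
By \eqref{growth} and $\|\cdot\|_{3/2}\le\|\cdot\|_3$, every element of the ball satisfies
\begin{equation}\label{ball}
\|\vp\|_{3/2}\le C\nu/\tau\le r/4 .
\end{equation}
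The last inequality holds for small $\nu$, because $r\tau=\delta/k_0$.

\subsection{Estimates of the nonlinear part}

\begin{lem}\label{lem:u}
If $\vp$ and $\vp'$ satisfy \eqref{ball}, then $\hat u[\vp]$ exists, and for $T\le t\le T_*$,
\begin{align}
|\hat u[\vp](t)|_{t,3r/4}&\lesssim\frac\nu\tau\,e^{-\frac32(T_*-t)/\tau},\label{u1}\\
|\hat u[\vp](t)-\hat u[\vp'](t)|_{t,0}&\lesssim\|\vp-\vp'\|_{3/2}\,e^{-\frac32(T_*-t)/\tau}.\label{u2}
\end{align}
\end{lem}

\begin{proof}
Let $p(t)=\int e^{r(T_*-t)|k|}|\vp(t,k)|\,dk$. Then
\begin{equation}\label{p}
|\vp\star n|_{t,\sigma}\le p(t)\,|n|_{t,\sigma},\qquad
\int_T^tp\,ds\le\|\vp\|_{3/2}\,e^{-\frac32(T_*-t)/\tau}\le\frac r4 .
\end{equation}

Suppose that $\p_tU-k\p_\xi U+\xi\,\vp\star U=G$, and let $r/4\le\sigma_0\le r$. Put $\sigma(t)=\sigma_0-\int_T^tp$, and consider the exponent $\Phi=\sigma(t)|\xi|+r(T_*-t)|k|$. Since $0\le\sigma(t)\le r$,
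\[
(\p_t-k\p_\xi)\Phi\le-p(t)|\xi| .
\]
This absorbs the term $\xi\,\vp\star\p_\xi^jU$ in the $L^1$ estimate of $e^\Phi\p_\xi^jU$. The remaining commutator $j\,\vp\star\p_\xi^{j-1}U$ is handled by Gronwall's inequality. Hence
\begin{equation}\label{transport}
|U(t)|_{t,\sigma_0-r/4}\lesssim|U(T)|_{T,\sigma_0}+\int_T^t|G(s)|_{s,\sigma_0}\,ds .
\end{equation}

We apply this to \eqref{eq:u} with $\sigma_0=r$. On the support of $\hat f^b(t,k,\xi)=\hat g^b(k,\xi+kt)$ we have $|k|\le2\kappa$ and $|\xi|\le|\xi+kt|+4\kappa T$. So \eqref{psi} gives
\begin{equation}\label{fb}
|\xi\hat f^b(t)|_{t,r}\lesssim A(\kappa T+H)\lesssim1 .
\end{equation}
By \eqref{mu1}, the function $\xi\hat\mu$ and its first two derivatives are integrable with weight $e^{r|\xi|}$. The source in \eqref{eq:u} thus has norm $\lesssim p(t)$. For the initial value, \eqref{psi}, \eqref{alpha} and \eqref{growth} give
\[
|\hat u(T)|_{T,r}\lesssim\alpha e^{rk_0(T_*-T)}=\alpha e^{\delta j_*}\lesssim\frac\nu\tau\,e^{-\frac32j_*}.
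\]
Together with \eqref{p}, these bounds prove \eqref{u1}.

To construct $\hat u[\vp]$ and justify the computation, replace the factor $\xi$ in $\xi\,\vp\star\hat u$ by $\xi_N=N\tanh(\xi/N)$. This equation is solved by Picard iteration, and the estimates above are uniform in $N$. By \eqref{transport} with $\sigma_0=r/2$, the solutions converge as $N\to\infty$.

Finally, $U=\hat u[\vp]-\hat u[\vp']$ vanishes at time $T$. Its source is
\[
G=-\xi\,\big((\vp-\vp')\hat\mu+(\vp-\vp')\star(\hat f^b+\hat u[\vp'])\big).
\]
By \eqref{u1},
\begin{equation}\label{xiu}
|\xi\hat u[\vp']|_{t,r/2}\lesssim r^{-1}|\hat u[\vp']|_{t,3r/4}\lesssim1 .
\end{equation}
So \eqref{transport} with $\sigma_0=r/2$ gives \eqref{u2}.
\end{proof}

\begin{prop}\label{prop:main}
There is a Schwartz function $Z$, depending only on $k_0$, with the following property. For all parameters satisfying \eqref{par}, there exist
\begin{equation}\label{alpha2}
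0<\alpha\le C(\kappa T)^{-1}e^{-c/\kappa},\qquad t_*\in(T,2T),
\end{equation}
and a classical solution of \eqref{eq:f} on $[0,t_*]$ with datum \eqref{data}, such that
\begin{equation}\label{Z}
\Big|\int_\R Z(x)E(t_*,x)\,dx\Big|\ge c(\kappa T)^{-2},\qquad
\|\p_x\rho(t_*)\|_{L^\infty}\ge c(\kappa T)^{-2}.
\end{equation}
The function $\iv^2(|f|+|\nabla_{x,v}f|)$ is bounded on $[0,t_*]\times\R^2$, and
\begin{equation}\label{extra}
\iv^2|\p_vf|\le C,\qquad \int_0^{t_*}\|E\|_{L^\infty}\,dt\le1 .
\end{equation}
\end{prop}

\begin{proof}
By \eqref{Kup}, \eqref{Gup}, \eqref{p} and \eqref{u1}, the right side of \eqref{fixed} has $\|\cdot\|_3$ norm at most
\[
C\tau\,\|\vp\|_{3/2}\,\sup_te^{\frac32(T_*-t)/\tau}|\hat u[\vp](t)|_{t,0}\le C\nu^2/\tau .
\]
Using \eqref{u2} as well, its Lipschitz constant on the ball is at most $C\nu$. We now fix $\nu$ small. The contraction principle gives a solution of \eqref{fixed} with
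\begin{equation}\label{NL}
\|\NLp\|_3\le\frac{\nu}{2\tau}.
\end{equation}

Together with \eqref{free}, this solves \eqref{eq:f} on $[0,T_*)$. By \eqref{u1}, $\iv^2f$ and its $(x,v)$ derivatives are bounded on compact subintervals. The field is continuous in time. In case (S) this follows from $\vp=k\hat W\hat f|_{\xi=0}$, and in case (C) from $\p_t\vp=\p_\xi\hat f|_{\xi=0}$. So the solution is classical.

The bound \eqref{alpha2} follows from \eqref{alpha} and \eqref{growth}, and it implies $\alpha T\lesssim1$. The first bound in \eqref{extra} follows from \eqref{fb} and \eqref{xiu} for $t\ge T$. For $t\le T$ it follows from \eqref{free}, the computation in \eqref{fb}, and $\alpha T\lesssim1$. The second bound follows from \eqref{ball}.

Choose $\zeta\in C_c^\infty((0,\infty))$ with $0\le\zeta\le1$ and $\zeta=1$ on $[k_0/2,k_0]$. By \eqref{alpha} and \eqref{NL},
\[
\int_{T_*-\tau}^{T_*}\!\int\zeta\vp\,dk\,dt\ge\alpha M_*-\|\NLp\|_3\ge\frac\nu{2\tau}.
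\]
Hence $\int\zeta\vp(t_*)\,dk\ge\nu/(2\tau^2)$ for some $t_*\in(T_*-\tau,T_*)$. With $Z=\hat\zeta$, this integral equals $i\int ZE(t_*)\,dx$. It also equals $\int(\zeta\hat W)\,k\hat\rho(t_*)\,dk$, which is $\lesssim\|\p_x\rho(t_*)\|_{L^\infty}$. This proves \eqref{Z}.
\end{proof}

\subsection{Proof of Theorem \ref{thm1}}
It remains to estimate the datum. The function $\check\chi$ is Schwartz with compactly supported Fourier transform, and $\theta/(\theta-iv)$ is analytic in a strip. Leibniz's rule therefore gives, for $N=i+n$ and all $k_1,\eta_1\in\R$,
\[
\big\|\langle x\rangle^a\iv^m\p_x^i\p_v^n\big(e^{\sqrt{-1}(k_1x+\eta_1v)}B\big)\big\|_{L^1}
\le C^{N+1}\kappa^{-1-a}\big(|k_1|+|\eta_1|+H+N\big)^N .
\]
We sum these bounds using
\[
(Y+N)^N\le2^N(Y^N+N^N),\qquad \sum_N\frac{z^N}{(N!)^\gamma}\le e^{\gamma z^{1/\gamma}} .
\]
With \eqref{par2} and \eqref{alpha2}, we obtain
\begin{equation}\label{norm}
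\|f_\ini\|_X\le\frac{C}{\kappa^{2+a}T}\Big(e^{C(\lambda H)^{1/\gamma}}+e^{C(\lambda T)^{1/\gamma}-c/\kappa}\Big).
\end{equation}
Here $C$ also depends on $a$, $m$, $\gamma$ and an upper bound for $\lambda$.

Take $H=1$ and $\kappa=(C_1/(\eps T))^{1/(2+a)}$, with $C_1$ large. For large $T$, condition \eqref{par} holds. The second exponent in \eqref{norm} is negative if $\gamma>2+a$ and $T$ is large. It is also negative if $\gamma=2+a$ and $\lambda\le c_0\eps$. In either case $\|f_\ini\|_X\le\eps$.

The bound \eqref{lower} is \eqref{Z}. We have $\int f_\ini\,dx=0$ because $\hat f_\ini$ vanishes near $k=0$. Finally,
\begin{equation}\label{pointwise}
|f_\ini(x,v)|\le C(\kappa T)^{-1}|\check\chi(Hv)|,
\end{equation}
and $\kappa T\to\infty$ as $T\to\infty$. This proves (2). \qed

\section{Proof of Theorem \ref{thm2}}\label{sec4}

In this section we assume (S), $a=0$ and $\gamma>2$.

\subsection{The Cauchy problem}
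Let $Y$ be the space of functions with $\iv^2(|f|+|\nabla f|)\in L^\infty$. Then $X\subset Y$ continuously, elements of $X$ vanish at infinity, and \eqref{mu1} implies $\mu\in Y$.

\begin{lem}\label{lem:cauchy}
For $f_\ini\in Y$, problem \eqref{eq:f} has a unique global solution that is bounded in $Y$ on bounded time intervals. As long as $\|E\|_{L^\infty}\le1$,
\begin{equation}\label{crude}
\|E(t)\|_{L^\infty}\le Ce^{Ct}\|\iv^2f_\ini\|_{L^\infty}.
\end{equation}
If a sequence of data is bounded in $Y$ and converges locally uniformly, then the fields converge locally uniformly to the field of the limit.
\end{lem}

\begin{proof}
The function $F=\mu+f$ is constant along characteristics, and velocities change by at most $P(t)=\int_0^t\|E\|_{L^\infty}$. Hence $\|\rho\|_{L^\infty}\lesssim1+P$, with a constant depending on the data. The kernel of $(1-\p_x^2)^{-1}$ is $\frac12e^{-|x|}$, so $\|E\|_{W^{1,\infty}}\lesssim\|\rho\|_{L^\infty}$. Gronwall's inequality bounds $P$, then the Lipschitz norm of the flow, and then the $Y$ norm of $f$.

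The difference $d=F-\tilde F$ of two solutions satisfies
\begin{equation}\label{diff}
\p_td+v\p_xd+E\p_vd=-(E-\tilde E)\,\p_v\tilde F,
\end{equation}
and $\|E-\tilde E\|_{L^\infty}\lesssim\|\iv^2d\|_{L^\infty}$. Gronwall's inequality for $\|\iv^2d\|_{L^\infty}$ gives uniqueness and the convergence of the usual iteration scheme. With $\tilde F=\mu$ it gives \eqref{crude}. The last assertion follows from the Arzel\`a--Ascoli theorem, dominated convergence and uniqueness.
\end{proof}

\subsection{Nonnegative data}
When $\mu$ decays fast, the tail of \eqref{data} can make $\mu+f_\ini$ negative. We repair this by raising the tail of $\mu$ on a very long interval.

\begin{prop}\label{prop:pos}
Let $\mu$ be as in Theorem \ref{thm2}(2), and let $\vartheta>0$. There are data $f_\ini^n\in X_+$, compactly supported in $x$, and times $t_n\to\infty$, such that
\[
\|f_\ini^n\|_X\to0,\qquad \|E^n(t_n)\|_{L^\infty}>t_n^{-1-\vartheta}.
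\]
\end{prop}

\begin{proof}
{\it Step 1: a reference solution.} Let $T\to\infty$. Put $\mu_1=e^{-\iv^{1/2}}$, which is analytic in a strip, and $\tilde\mu=\mu+T^{-10}\mu_1$. For large $T$, $\tilde\mu$ satisfies \eqref{mu1}--\eqref{mu2} with uniform constants. Choose
\[
\kappa=T^{-\frac12+\vartheta'},\qquad H=C_2(\log T)^2,\qquad 0<\vartheta'<\min\Big\{\frac\vartheta2,\ \frac12-\frac1\gamma\Big\}.
\]
Apply Proposition \ref{prop:main} to $\tilde\mu$. Call the resulting datum $\tilde f_\ini$, and the solution $\tilde F=\tilde\mu+\tilde f$. Since $\gamma>2$, we have $e^{C(\lambda H)^{1/\gamma}}=T^{o(1)}$. So \eqref{norm} and \eqref{Z} give
\begin{equation}\label{ref}
\|\tilde f_\ini\|_X\le T^{-2\vartheta'+o(1)},\qquad \Big|\int Z\tilde E(t_*)\,dx\Big|\ge cT^{-1-2\vartheta'}.
\end{equation}

We claim that $|\tilde f_\ini|\le\tilde\mu$. Choose $v_0>0$ such that $\mu\ge\mu(0)/2$ on $|v|\le v_0$. There the claim follows from \eqref{pointwise}. Since $\chi$ is Gevrey-$2$, we have $|\check\chi(Hv)|\le Ce^{-c|Hv|^{1/2}}$. For $|v|\ge v_0$ this is at most $T^{-10}\mu_1(v)$, provided $C_2$ is large. The claim follows.

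{\it Step 2: localization.} Let $0\le\chi_0\le1$ be a compactly supported Gevrey-$2$ function, equal to $1$ on $[-1,1]$. Set
\[
f_\ini=\chi_0(x/T^9)\,\big(T^{-10}\mu_1+\tilde f_\ini\big).
\]
Then $\mu+f_\ini=(1-\chi_0)\mu+\chi_0(\tilde\mu+\tilde f_\ini)\ge0$. By Leibniz's rule,
\[
\|f_\ini\|_X\lesssim T^{-1}+\|\tilde f_\ini\|_X\to0 .
\]
Let $F=\mu+f$ be the solution with this datum. If $\|E(t)\|_{L^\infty}$ reaches $1$ at some first time $t\le2T$, then this time is large by \eqref{crude}, and we are done. So we may assume $\|E\|_{L^\infty}\le1$ on $[0,2T]$.

{\it Step 3: comparison.} Both $F$ and $\tilde F$ solve (VP), with the field given by the kernel $\frac q2\operatorname{sgn}(x)e^{-|x|}$ acting on the total density. Their difference $d$ satisfies \eqref{diff}, and it vanishes at $t=0$ for $|x|\le T^9$.

Both initial data are bounded by $Ce^{-|v|^{1/2}}$, and velocities change by at most $2T$ on $[0,t_*]$. Hence
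\[
\int_{|v|\ge T^5}|d|\,dv\lesssim e^{-T^{5/2}/2}.
\]
For $|v|\le T^5$, the characteristic through $(t,x,v)$ stays within distance $3T^6$ of $x$. Put
\[
D(t)=\sup_xe^{-|x|/T^6}|E-\tilde E|(t,x).
\]
Integrating \eqref{diff} along this characteristic and using \eqref{extra}, we get
\[
|d(t,x,v)|\lesssim\mathbf 1_{|x|\ge T^9/2}+e^{|x|/T^6}\sup_{|v'-v|\le2T}\langle v'\rangle^{-2}\int_0^tD\,ds .
\]
Integrate in $v$ and convolve with $e^{-|x|}$. This gives
\[
D(t)\lesssim e^{-T^{5/2}/2}+T^5e^{-T^3/2}+T\int_0^tD\,ds .
\]
By Gronwall's inequality, $D\le e^{-T^2}$ on $[0,t_*]$ for large $T$.

Both fields are uniformly bounded; for $\tilde E$ this follows from \eqref{extra} and the bound on $\tilde F(0)$. Splitting the integral at $|x|=T^6$, we find
\[
\Big|\int Z\,(E-\tilde E)(t_*)\,dx\Big|\lesssim T^{-6}.
\]
With \eqref{ref}, this gives $\|E(t_*)\|_{L^\infty}\ge cT^{-1-2\vartheta'}>t_*^{-1-\vartheta}$ for large $T$.
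\end{proof}

\subsection{Proof of Theorem \ref{thm2}}
For $N\ge1$, let $\mathcal O_N$ be the set of $f_\ini\in X$ such that $\|E(t)\|_{L^\infty}>t^{-1-1/N}$ for some $t>N$. Every element of $\bigcap_N\mathcal O_N$ satisfies \eqref{generic}. By Lemma \ref{lem:cauchy}, each $\mathcal O_N$ is open. The spaces $X$ and $X_+$ are complete. So by Baire's theorem it suffices to show that $\mathcal O_N$ is dense in $X$, and that $\mathcal O_N\cap X_+$ is dense in $X_+$.

Let $f_\ini\in X$. By Theorem \ref{thm1} there is $f^*\in\mathcal O_N$ of arbitrarily small norm. Put
\[
f^y(x,v)=f_\ini(x,v)+f^*(x-y,v).
\]
The norm is translation invariant, so $\|f^y-f_\ini\|_X=\|f^*\|_X$. As $y\to\infty$, the translates $f^y(\cdot+y,\cdot)$ stay bounded in $Y$ and converge locally uniformly to $f^*$. By Lemma \ref{lem:cauchy} and the translation invariance of \eqref{eq:f}, we have $f^y\in\mathcal O_N$ for large $y$. This proves (1).

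Now let $f_\ini\in X_+$. Take $f^*\in\mathcal O_N\cap X_+$ of small norm from Proposition \ref{prop:pos}. Let $0\le\chi_1\le1$ be a compactly supported Gevrey-$2$ function, equal to $1$ on the $x$-support of $f^*$. Put
\[
f^y(x,v)=(1-\chi_1(x-y))\,f_\ini(x,v)+f^*(x-y,v).
\]
At each point, $\mu+f^y$ is a convex combination of $\mu+f_\ini$ and $\mu+f^*(\cdot-y,\cdot)$. So $f^y\in X_+$. By Leibniz's rule and dominated convergence, $\|\chi_1(\cdot-y)f_\ini\|_X\to0$ as $y\to\infty$. The argument used for (1) then shows that $f^y\in\mathcal O_N$ for large $y$, which proves (2). \qed

\end{document}
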